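\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\title{Zeros of quaternionic eigenforms at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

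\begin{abstract}
We prove that a Hecke eigenform of any weight on the Shimura curve of
discriminant $6$ has no zero at a CM point, apart from the zeros forced by its
transformation law. All its other zeros are therefore transcendental. We also
prove the definite analogue: once its mirror factors are removed, a Hecke
spherical harmonic for the Hurwitz order has no rational zero. Both results
give nonvanishing of central Rankin $L$-values with no restriction on the size
of the weight or of the discriminant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper determines, in every weight, the CM zeros of the Hecke eigenforms on
two quaternion algebras over $\BQ$. We describe the indefinite algebra first.
Let $B$ have discriminant $6$, let $\CO_B$ be a maximal order, and fix an
embedding $B\subset M_2(\BR)$ with algebraic entries. Let $\Gamma$ be the image
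in $PGL_2(\BR)^+$ of the norm one group of $\CO_B$, and let $\Gamma^*$ be the
image of the elements of positive norm which normalize $\CO_B$. The Shimura
curve $X=\Gamma\backslash\fH$ has signature $(0;2,2,3,3)$, and
$\Gamma^*/\Gamma\cong(\BZ/2)^2$. The group $\Gamma^*$ is the triangle group
$(2,4,6)$, whose vertices are CM points of discriminants $-24$, $-4$, $-3$
respectively (see \cite{El}). We write $e(\tau)$ for the order of the stabilizer
of $\tau\in\fH$ in $\Gamma^*$. So $e(\tau)=1$ outside these three orbits.

By an \emph{eigenform} we mean a nonzero holomorphic form of even weight
$k\ge4$ for $\Gamma$ which is an eigenvector of $T_q$ for all primes $q\nmid 6$.
Up to scalars, eigenforms correspond to newforms of weight $k$ and level $6$
\cite{JL}. By multiplicity one $\Gamma^*$ acts on an eigenform $f$ through a
sign character. This character and the weight prescribe $\ord_\tau f$ modulo
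$e(\tau)$. Our main result says that at a CM point the order is always the least
one allowed.

\begin{thm}\label{thm1}
Let $f$ be an eigenform of any weight on $X$. At every CM point $\tau\in\fH$,
$$\ord_\tau f<e(\tau).$$
In particular $f(\tau)\ne0$ unless $\tau$ has discriminant $-3$, $-4$ or $-24$.
\end{thm}

\begin{cor}\label{cor}
Every zero of an eigenform on $X$, other than an elliptic point of $\Gamma^*$,
is a transcendental number.
\end{cor}

By the valence formula there are $k/24+O(1)$ such zeros modulo $\Gamma^*$,
counted with multiplicity.

For the definite case let $\CH$ be the Hurwitz order in Hamilton's quaternion
algebra $D$ over $\BQ$, and let $\CH(n)$ be its set of elements of norm $n$. We
identify $\bx=(x,y,z)$ with $x\qi+y\qj+z\qk$. A \emph{Hecke harmonic} is a
nonzero homogeneous harmonic polynomial $\varphi(\bx)$ which is invariant under
conjugation by $\CH^\times$ and is an eigenvector of
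$$T_q\varphi(\bx)=\sum_{\gamma\in\CH^\times\backslash\CH(q)}
\varphi(\gamma\bx\gamma^{-1})$$
for all odd primes $q$. Hecke harmonics of degree $\ell>0$ correspond to
newforms of weight $2\ell+2$ and level $2$. The CM points are now the rational
directions. By multiplicity one $\varphi$ is also an eigenvector of $1+\qi$.
Hence there are $a,b\in\{0,1\}$ such that a transposition of two variables
multiplies $\varphi$ by $(-1)^a$, and a change of one sign multiplies it by
$(-1)^b$. It follows that $\varphi$ is divisible by its \emph{mirror factor}
$$P_\varphi=\bigl((x^2-y^2)(y^2-z^2)(z^2-x^2)\bigr)^a(xyz)^b.$$

\begin{thm}\label{thm2}
Let $\varphi$ be a Hecke harmonic of any degree. The polynomial
$\varphi/P_\varphi$ has no zero in $\BQ^3\smallsetminus\{0\}$.
\end{thm}

Through Waldspurger's formula both theorems give nonzero central values. For
example, take any newform of level $6$ and any imaginary quadratic field, with
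three exceptions, in which $2$ and $3$ do not split. Then some unramified Hecke
character of infinity type $(k/2,-k/2)$ gives a nonzero central Rankin
$L$-value. The precise statements are in Theorem \ref{thm3} of Section \ref{s5}.

For $SL_2(\BZ)$, Schneider's theorem shows that a zero of a form with algebraic
coefficients is either CM or transcendental. Tretkoff \cite{Tr} extended this to
cuspidal triangle groups. The difficulty is to exclude the CM zeros. Kohnen
\cite{Ko} did so for Eisenstein series, and Gun and Saha \cite{GS} studied
further explicit families. Eigenforms on $X$ have been computed by Yang
\cite{Ya}, but we know of no modular or Shimura curve for which the CM zeros of
the cuspidal eigenforms had been determined in all weights. For a \emph{fixed}
form and large discriminant, nonvanishing at CM points and its consequences for
$L$-values are known from Michel and Venkatesh \cite{MV} and from Burungale and
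Hida \cite{BH}.

On definite algebras, Martin and Wiebe \cite{MW} conjectured that in trivial
weight and growing level almost all eigenforms have only forced zeros. Theorem
\ref{thm2} proves the counterpart for growing weight on $\CH$, with no
exceptions. Ochiai, Wakatsuki and Yokoyama \cite{OWY} used congruences modulo
$2$ to obtain nonvanishing results for Hecke harmonics of degree at most $40$ by
computer. The closest theorem valid in all weights is Jin's proof \cite{Jin}
that the central value of a level one eigenform of root number $+1$ is nonzero.
It uses the equations for $T_3$ and $T_5$ on $q$-expansions modulo $2$.

There are no $q$-expansions in our situation. We work instead at a prime $p$
which ramifies in the algebra, with $p=3$ for $B$ and $p=2$ for $D$. Up to
symmetry, all CM points then lie in three small $p$-adic discs or polydiscs,
each centered at a point with a nontrivial stabilizer. On each of them a Hecke
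equation becomes a differential equation whose dominant part has order at most
$4$, whatever the weight. The stabilizer leaves only one free initial value, and
the corresponding Taylor term dominates all the others.

Replacing an element of a group ring by its leading part in a completed
enveloping algebra is an idea of Ardakov and Wadsley \cite{AW}, used by Fu
\cite{Fu} to bound multiplicities in the weight aspect. Analyticity of Hecke
actions was studied by Pan \cite{Pan}. Our local computations are direct and do
not use their theorems. We do not settle the case of $SL_2(\BZ)$, where CM
points can have conductor divisible by any power of $p$.

\subsection{Notations}\label{s1,s1}
We take $p=3$ in Section \ref{s3} and $p=2$ in Section \ref{s4}, and we fix a
field isomorphism $\BC\cong\BC_p$. The ring of integers of $\BC_p$ is $\CO$ and
its maximal ideal is $\fm$. We normalize $\val(p)=1$ and $|p|=1/p$. Polynomials
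and bounded power series carry the Gauss norm. If $\sigma(n)$ is the sum of the
digits of $n$ in base $p$, then $\val(n!)=(n-\sigma(n))/(p-1)$. The unramified
quadratic extension of $\BZ_3$ is $\BZ_9=\BZ_3[\iota]$, with $\iota^2=-1$.

We put $\kappa=k/2$ and define $F|\gamma$ by
$(F|\gamma)(dz)^\kappa=\gamma^*(F\,(dz)^\kappa)$. In $\CH$ we single out
$$\varpi=\qi+\qj+\qk,\qquad \omega=\frac{-1+\varpi}2,\qquad \qj'=\qi-\qj .$$
Thus $\varpi^2=-3$, $\omega^3=1$, $\qj'^2=-2$ and $\qj'\varpi=-\varpi\qj'$. We fix an
embedding of $\BQ(\varpi)$ in $\BC_p$ and keep the same letters for the images.

\section{Preliminaries}\label{s2}

We list the coset representatives to be used, transfer an eigenform to the
$3$-adic upper half plane, and prove two lemmas on differential operators.

\subsection{Hecke representatives}\label{s2,s1}

\begin{lem}\label{reps}
Let $\epsilon$ run over $\qi,\qj,\qk$, and let $\zeta$ run over the sixth roots
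of unity in $\BZ[\omega]$. The following are systems of representatives of
$\CH^\times\backslash\CH(n)$:
\begin{align*}
n=3:&\quad \qi\pm\qj\pm\qk; & n=5:&\quad 1\pm2\epsilon;\\
n=10:&\quad 1\pm3\epsilon; & n=10:&\quad 2+\zeta\varpi\qj'.
\end{align*}
\end{lem}
\begin{proof}
By Hurwitz the number of classes is the sum of the odd divisors of $n$. If
$\gamma$ and $\gamma'$ are equivalent then $n$ divides $\tr(\gamma'\bar\gamma)$.
For distinct members of the four lists this trace lies in $\{\pm2\}$,
$\{2,-6\}$, $\{2,-16\}$ and $\{14,2,-4\}$ respectively.
\end{proof}

\subsection{The $3$-adic uniformization}\label{s2,s2}
Identify $D\otimes\BQ_3$ with $M_2(\BQ_3)$ and put
$\Omega=\BP^1(\BC_3)\smallsetminus\BP^1(\BQ_3)$. Let $\Lambda$ and $\Lambda^*$ be
the images in $PGL_2(\BQ_3)$ of the norm one group of $\CH[1/3]$ and of
$\CH[1/6]^\times$. The norm modulo squares gives
$\Lambda^*/\Lambda\cong(\BZ/2)^2$.

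The theorem of \v Cerednik and Drinfeld \cite[Chapter III]{BC} uniformizes the
tower of Shimura curves of level prime to $3$ by $\Omega$, compatibly with the
Hecke action away from $3$. Since $\CH$ has class number one, it gives a rigid
analytic map $\Pi:\Omega\to X_{\BC_3}$ with the following properties.
\begin{enumerate}
\item[(U1)] $\Pi$ identifies $X_{\BC_3}$ with $\Lambda\backslash\Omega$.
\item[(U2)] For a prime $q\nmid6$ the correspondence $T_q$ sends $\Pi(z)$ to
$\sum\Pi(\gamma z)$, where $\gamma$ runs over $\CH^\times\backslash\CH(q)$.
\item[(U3)] Over each point of $X$, the maps $\Pi$ and $\fH\to X$ have the same
ramification index.
\end{enumerate}
Property (U3) holds because both uniformizations are unramified at a
sufficiently deep level.

Write $e(z)$ for the order of the stabilizer of $z\in\Omega$ in $\Lambda^*$.
Call $z$ \emph{quadratic} if it lies in a quadratic extension of $\BQ_3$. An
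eigenform $f$ defines a meromorphic $\kappa$-differential
$f(\tau)(d\tau)^\kappa$ on $X$. Let $F(z)(dz)^\kappa$ be its pullback by $\Pi$.

\begin{prop}\label{transfer}
The function $F$ is nonzero and rigid analytic on $\Omega$, and:
\begin{enumerate}
\item $F|\gamma=\pm F$ for $\gamma\in\Lambda^*$, with sign $+$ on $\Lambda$.
\item $\sum_{\gamma\in\CH^\times\backslash\CH(10)}F|\gamma$ is a multiple of $F$.
\item If $\tau\in\fH$ and $z\in\Omega$ lie over the same point of $X$, then
$\ord_\tau f=\ord_zF$ and $e(\tau)=e(z)$. If $\tau$ is CM then $z$ is quadratic.
\end{enumerate}
\end{prop}
\begin{proof}
The equality of orders, and hence the analyticity of $F$, follows from (U3).

An automorphism of $X\cong\BP^1$ which preserves the ramification indices
$(2,2,3,3)$ is determined by the way it permutes these four points. So there
are at most four of them. Both $\Gamma^*/\Gamma$ and $\Lambda^*/\Lambda$ supply
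four, so the two groups coincide. This proves (1) and $e(\tau)=e(z)$.

By (U2), $\sum_{\CH^\times\backslash\CH(5)}F|\gamma$ is a multiple of $F$. The
element $1+\qi$ normalizes $\CH$, and $\CH(10)=(1+\qi)\CH(5)$. Together with (1)
this gives (2).

If $\tau$ is CM, its quadratic order contains an element of some prime norm
$q>3$. Hence $\Pi(z)$ occurs in $T_q\Pi(z)$. By (U1) and (U2), $z$ is fixed by an
element of $D$ of norm $q$. This element is not a scalar, so $z$ is quadratic.
\end{proof}

We will use the reduction map from $\Omega$ to the tree of $PGL_2(\BQ_3)$. A
quadratic point lies over a vertex if its field is unramified, and over the
midpoint of an edge if its field is ramified. The fibers over vertices and
midpoints are affinoids, so $F$ is bounded on each of their residue discs.

Let $o$ be the vertex of the maximal order $\CH\otimes\BZ_3$. The group
$\CH^\times/\pm1$ reduces isomorphically onto $PSL_2(\BF_3)$, so it is transitive
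on the four edges at $o$. The element $\varpi$ has norm $3$ and moves $o$ to a
neighbor. Therefore $\Lambda^*$ is transitive on vertices and on edges.

\subsection{Differential operators}\label{s2,s3}

\begin{lem}\label{cosh}
Let $L_1,L_2,L_3$ be operators of norm at most $1$ on a Banach space over
$\BC_p$. Suppose that $p=2$ and $\val\theta=2$, or that $p=3$ and $\val\theta=1$.
A common eigenvector of $\sum_jL_j^2$ and
$\sum_j(\exp(\theta L_j)+\exp(-\theta L_j))$ is an eigenvector of
$$\sum_jL_j^4+\sum_{n\ge3}c_n\sum_jL_j^{2n},\qquad
c_n=\frac{24\,\theta^{2n-4}}{(2n)!}.$$
Here $c_n\to0$. For $n\ge3$ we have $\val c_n\ge3$ if $p=2$, and $\val c_n\ge1$ if
$p=3$.
\end{lem}
\begin{proof}
Expand the exponentials, remove the terms of degrees $0$ and $2$, and divide by
$\theta^4/12$. For $p=2$ we have $\val c_n=2n-5+\sigma(n)$. For $p=3$ we have
$\val((2n)!)\le n-1$, so $\val c_n\ge n-2$.
\end{proof}

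Now let $p=3$. We call $P=\sum_{n\ge0}a_n(y)\partial_y^n$ \emph{regular of order
$d$} if the $a_n\in\CO[[y]]$ tend to $0$, if $a_n\in3\CO[[y]]$ for $n>d$, and if
$a_d(0)$ is a unit. This property is preserved by conjugation by a unit of
$\CO[[y]]$. It is also preserved by a change of coordinate
$y'\in y\,\CO[[y]]^\times$.

\begin{lem}\label{dominant}
Let $h\ne0$ be a bounded power series which is an eigenvector of a regular
operator of order $d$. Suppose that all exponents in $h$ are congruent to $n_0$
modulo $d$, where $0\le n_0<d$. Then $h/y^{n_0}$ has no zero in $3\CO$.
\end{lem}
\begin{proof}
The operator has norm at most $1$, so the eigenvalue lies in $\CO$. Put
$m_n=h^{(n)}(0)$ and $M=\sup|m_n|$, so that $0<M<\infty$. Differentiate the
eigenvalue equation $j$ times and set $y=0$. This expresses $a_d(0)m_{j+d}$ as an
$\CO$-linear combination of $m_0,\dots,m_{j+d-1}$, up to an error of absolute
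value at most $M/3$. Among $m_0,\dots,m_{d-1}$ only $m_{n_0}$ can be nonzero. By
induction $|m_n|\le\max(|m_{n_0}|,M/3)$ for all $n$. Hence $M=|m_{n_0}|$.

Let $y\in3\CO$ and $n\ge n_0+d$. The ratio of the term $m_ny^{n-n_0}/n!$ of
$h/y^{n_0}$ to its constant term has valuation at least
$$n-n_0-\frac{n-1}2\ \ge\ \frac{d+1-n_0}2>0.\qedhere$$
\end{proof}

\section{The Shimura curve of discriminant 6}\label{s3}

In this section $F$ is the function of Proposition \ref{transfer}. We bound its
order at unramified quadratic points, then at ramified ones, and finally return
to $X$.

\subsection{Unramified case}\label{s3,s1}

\begin{prop}\label{unram}
If $z_0\in\Omega$ lies in $\BQ_3(\iota)$, then $\ord_{z_0}F<e(z_0)$.
\end{prop}
\begin{proof}
We may assume that $z_0$ lies over $o$. It then reduces to one of the six points
of $\BP^1(\BF_9)\smallsetminus\BP^1(\BF_3)$. The group $PSL_2(\BF_3)$ permutes them
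transitively, and the fixed points of $\qi$ reduce to two of them. Use the
coordinate $y$ given by the isomorphism $\CH\otimes\BZ_9\cong M_2(\BZ_9)$ with
$$\qi\mapsto\begin{pmatrix}\iota&0\\0&-\iota\end{pmatrix},\qquad
\qj\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\qk\mapsto\begin{pmatrix}0&\iota\\\iota&0\end{pmatrix}.$$
It differs from a standard coordinate at $o$ by an element of $GL_2(\BZ_9)$. So
we may assume $y(z_0)\in3\BZ_9$, and $F$ is a bounded power series in $y$.

For $\epsilon=\qi,\qj,\qk$ the derivatives of $F\mapsto F|\exp(t\epsilon)$ at $t=0$
are
\begin{gather*}
L_1=\iota(2y\partial_y+k),\qquad L_2=(1+y^2)\partial_y+ky,\\
L_3=\iota\bigl((1-y^2)\partial_y-ky\bigr).
\end{gather*}
They have norm at most $1$ and satisfy $\sum L_j^2=-k(k-2)$. The function
$F|\exp(t\epsilon)$ is analytic for $|t|<3^{-1/2}$ and $|y|<1$. By Taylor's formula
in $t$ it equals $\exp(tL_j)F$.

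Put $\theta=\arctan3\in3\BZ_3^\times$. Then $1\pm3\epsilon$ is a scalar multiple of
$\exp(\pm\theta\epsilon)$. By Lemma \ref{reps} and Proposition \ref{transfer}(2),
$F$ is an eigenvector of the operator of Lemma \ref{cosh}. The coefficient of
$\partial_y^4$ in $\sum L_j^4$ has the value $2$ at $y=0$, so that operator is
regular of order $4$.

The element $1+\qi\in\Lambda^*$ acts by $y\mapsto\iota y$. Hence the exponents of $F$
lie in one class modulo $4$, and the point $y=0$ has a stabilizer of order at
least $4$. By Lemma \ref{dominant} the only possible zero of $F$ in $3\CO$ is
$y=0$, and its order is at most $3$.
\end{proof}

\subsection{Ramified case}\label{s3,s2}
Choose $r\in\BZ_3$ with $r^2=-2$. Let $w$ be the coordinate on which $D^\times$
acts through
$$\alpha+\beta\qj'\mapsto
\begin{pmatrix}\alpha&r\beta\\ r\bar\beta&\bar\alpha\end{pmatrix}
\qquad(\alpha,\beta\in\BQ(\varpi)).$$
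In the coordinate $z=\varpi(1+w)/(1-w)$ the action is through $PGL_2(\BQ_3)$. The
circle $|z|=|\varpi|$ is the fiber over the midpoint of an edge. It consists of
all $w\not\equiv\pm1\pmod\fm$, including $\infty$. The following elements of
$\Lambda^*$ act on it:
\begin{equation}\label{sym}
\begin{aligned}
\omega&:w\mapsto\omega^2w,&\qquad \varpi&:w\mapsto-w,\\
\qj'&:w\mapsto1/w,&\qquad \varpi\qj'&:w\mapsto-1/w.
\end{aligned}
\end{equation}

\begin{lem}\label{two}
A ramified quadratic point is $\Lambda^*$-equivalent to a point with
$w\in\varpi\CO$ or $w\in\iota+\varpi\CO$.
\end{lem}
\begin{proof}
We may assume $|z|=|\varpi|$. Since $z$ lies in $\BQ_3(\sqrt{-3})$ or
$\BQ_3(\sqrt3)$, the unit $z/\varpi$ reduces to $\pm1$ or $\pm\iota$. So
$w=(z-\varpi)/(z+\varpi)$ reduces to $0$, $\infty$ or $\pm\iota$. By (\ref{sym}) we
may assume that it reduces to $0$ or $\iota$. Finally $w$ lies in
$\BQ_3(\iota,\varpi)$, which has $\varpi$ as a uniformizer.
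\end{proof}

From now on $F$ is written in the coordinate $w$. We work on the two residue
discs $|w|<1$ and $|w-\iota|<1$. Both are stable under $\omega\in\Lambda$, and
$W=w^3$ identifies their quotients with the discs $|W|<1$ and $|W+\iota|<1$. The
function $w^\kappa F$ is invariant under $\omega$. Choose $\nu\in\{0,1,2\}$ and
$g\in\BZ$ with $\nu+\kappa=3g$. On either disc we then have
$$F(w)=w^\nu h(W),$$
with $h$ bounded and analytic. It is nonzero because $\Omega$ is connected.

\begin{prop}\label{second}
On either disc $h$ is an eigenvector of an operator $P=\sum a_n(W)\partial_W^n$,
where the $a_n\in\BZ_3\langle W\rangle$ tend to $0$ and
$$a_2\equiv(W^2-1)^2,\qquad a_n\equiv0\quad(n>2)\pmod3 .$$
\end{prop}
\begin{proof}
Put $c=r\varpi/2$, so that $c^2=3/2$. The element $2+\zeta\varpi\qj'$ acts by
$w\mapsto(w+\zeta c)/(1-\zeta^{-1}cw)$. By Lemma \ref{reps} and Proposition
\ref{transfer}(2), $F$ is an eigenvector of
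$$TF(w)=\frac16\sum_{\zeta^6=1}(1-\zeta^{-1}cw)^{-k}
F\left(\frac{w+\zeta c}{1-\zeta^{-1}cw}\right).$$
On a residue disc the right side is analytic in $c$ for $|c|<1$. Its Taylor
coefficients in $c$ are fixed differential operators applied to $F$, so they can
be found by taking $F=w^n$. The binomial theorem gives
$$Tw^n=\sum_{\substack{i,j\ge0\\ i\equiv j\ (6)}}c^{i+j}\binom ni
\binom{n+k+j-1}jw^{n-i+j}.$$
Put $\Theta=W\partial_W$. Then $w\partial_w$ acts on $h$ as $3\Theta+\nu$. So $T$ acts
on $h$ as $\sum_{i\equiv j\ (6)}T_{ij}$, where
$$T_{ij}=\Bigl(\frac32\Bigr)^{(i+j)/2}W^{(j-i)/3}\binom{3\Theta+\nu}i
\binom{3\Theta+\nu+k+j-1}j .$$
Negative powers of $W$ do not really occur. Indeed, if $i-j=3m>0$, the first
binomial coefficient is divisible by the monic polynomial
$\Theta(\Theta-1)\cdots(\Theta-m+1)=W^m\partial_W^m$, and the quotient has the same
Gauss norm.

For an integer $t$, at least $\lfloor i/3\rfloor$ of the linear factors in the
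numerator of $\binom{3\Theta+t}i$ are divisible by $3$. So this polynomial has
Gauss valuation at least $-\val(\lfloor i/3\rfloor!)\ge-i/6$, and it is integral
for $i\le8$. Hence $T_{ij}$ has valuation at least $(i+j)/3$, and at least $4$
when $i+j=8$. Its coefficients are rational. Therefore the sum converges, and
all terms with $i+j\ge8$ are divisible by $81$.

Six terms remain. We have $T_{00}=1$ and
\begin{align*}
T_{11}&=\tfrac32\bigl(9(\Theta+g)^2-\kappa^2\bigr),\\
T_{22}&=\tfrac9{16}\bigl(9(\Theta+g)^2-\kappa^2\bigr)
\bigl(9(\Theta+g)^2-(\kappa+1)^2\bigr).
\end{align*}
In particular $T_{22}$ is constant modulo $81$. The terms $T_{33}$, $T_{60}$ and
$T_{06}$ carry the factor $27/8$. Modulo $3$ the polynomial $\binom{3\Theta+t}3$
has leading term $\Theta$, and $\binom{3\Theta+t}6$ has leading term $-\Theta^2$.

It follows that $\sum T_{ij}$ is a constant plus $27P$, where $P$ is integral
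and has order at most $2$ modulo $3$. Note that $1/2\equiv1/8\equiv-1\pmod 3$. So
$T_{11}$, $T_{33}$, $T_{60}$ and $T_{06}$ contribute $-W^2$, $-W^2$, $1$ and $W^4$ to
$a_2$ modulo $3$. Their sum is $(W^2-1)^2$.
\end{proof}

\begin{prop}\label{ram}
If $z_0\in\Omega$ is a ramified quadratic point, then $\ord_{z_0}F<e(z_0)$.
\end{prop}
\begin{proof}
We treat the two cases of Lemma \ref{two}.

{\bf Case $w(z_0)\in\varpi\CO$.} Here $W(z_0)\in3\CO$. The operator $P$ is regular
of order $2$ in the coordinate $W$. The symmetry $\varpi$ shows that $h$ is even
or odd. By Lemma \ref{dominant} the only possible zero of $F$ in $\varpi\CO$ is
$w=0$, and its order is at most $\nu+3\le5$. The stabilizer of this point
contains $\omega$ and $\varpi$, so it has order at least $6$.

{\bf Case $w(z_0)\in\iota+\varpi\CO$.} Use the coordinate $y=(W+\iota)/(W-\iota)$ on
the disc $|W+\iota|<1$. Then $y(z_0)\in3\CO$. The function $G=w^\kappa F=W^gh$ is an
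eigenvector of $W^gPW^{-g}$. This operator is regular of order $2$, because
$(W^2-1)^2=4$ at $W=-\iota$.

We have $F(dw)^\kappa=G\,(dw/w)^\kappa$. The symmetry $\varpi\qj'$ changes the signs
of $dw/w$ and of $y$. So $G$ is even or odd in $y$. By Lemma \ref{dominant}, $F$
can vanish at $z_0$ only if $w(z_0)^3=-\iota$, and the zero is then simple. Such a
point is equivalent under a power of $\omega$ to $w=\iota$, which is fixed by
$\varpi\qj'$. Hence $e(z_0)\ge2$ in that case.
\end{proof}

\subsection{Global case}\label{s3,s3}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{transfer}(3), a CM point $\tau$ corresponds to a quadratic
point $z$ with $\ord_\tau f=\ord_zF$ and $e(\tau)=e(z)$. Propositions \ref{unram}
and \ref{ram} cover all quadratic points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The curve $X$, its elliptic points and its Hecke correspondences are defined
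over $\overline\BQ$. By multiplicity one, a nonzero multiple of
$f(\tau)(d\tau)^\kappa$ is defined over $\overline\BQ$. So a zero $\tau$ maps to
$X(\overline\BQ)$, and the polarized abelian surface $\BC^2/\CO_B\binom\tau1$ is
defined over $\overline\BQ$.

Suppose that $\tau$ is algebraic. The period point of this surface in Siegel
space then has algebraic entries. By the theorem of Cohen, Shiga and Wolfart
\cite{Co,SW}, a polarized abelian variety over $\overline\BQ$ with an algebraic
period point has complex multiplication. Hence $\tau$ is a CM point, and Theorem
\ref{thm1} gives $e(\tau)>1$.
\end{proof}

\section{Hecke harmonics}\label{s4}

Now $p=2$, and $\varphi\in\BC_2[x,y,z]$ is a Hecke harmonic of degree $\ell$ and
type $(a,b)$. We first turn $T_5$ and $T_3$ into differential equations. We then
expand $\varphi$ around the directions $(0,0,1)$, $(1,1,0)$ and $(1,1,1)$.

\subsection{Two differential equations}\label{s4,s1}
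A differential operator is called \emph{integral} if its coefficients lie in
$\CO[x,y,z]$. Let $L_1=y\partial_z-z\partial_y$, and define $L_2$, $L_3$ by cyclic
permutation. The operator $C=\sum L_j^2$ acts on $\varphi$ by $-\ell(\ell+1)$. Put
$$Q=\frac12\Bigl(C^2-\sum_jL_j^4\Bigr)
=\sum_{i<j}L_i^2L_j^2-\frac12\sum_{i<j}[L_i^2,L_j^2].$$

\begin{lem}\label{T5}
The operator $Q$ is integral. There are $\lambda\in\CO$ and a convergent sum $R$
of integral operators such that
\begin{equation}\label{eq5}
Q\varphi=\lambda\varphi+4R\varphi .
\end{equation}
\end{lem}
\begin{proof}
In characteristic $2$ we have $[A^2,A']=[A,[A,A']]$. For $i\ne j$ this gives
$[L_j^2,L_i]\equiv[L_j,[L_j,L_i]]=-L_i$ modulo $2$. Hence
$[L_i^2,L_j^2]\equiv[L_i,[L_i,L_j^2]]\equiv0$, and $Q$ is integral.

Conjugation by $1\pm2\epsilon$ is a rotation about a coordinate axis with cosine
$-3/5$ and sine $\pm4/5$. Let $\theta=\arcsin(4/5)\in4\BZ_2^\times$. Then
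$\cos\theta=-3/5$, since this is the square root of $9/25$ congruent to $1$
modulo $4$. So $T_5=\sum_j(\exp(\theta L_j)+\exp(-\theta L_j))$, and Lemma
\ref{cosh} gives (\ref{eq5}). The eigenvalue $\lambda$ lies in $\CO$ because $Q-4R$
has norm at most $1$.
\end{proof}

Let $d$ run over the four vectors $(1,\pm1,\pm1)$, and put
$$A_n=\frac1{n!}\sum_d(d\cdot\bx)^n(d\cdot\nabla)^n .$$

\begin{lem}\label{T3}
There is $\mu\in\CO$ such that
\begin{equation}\label{eq3}
\sum_{n\ge2}(-2/3)^nA_n\varphi=16\mu\varphi .
\end{equation}
\end{lem}
\begin{proof}
Conjugation by $d$ is the map $\bx\mapsto-\bigl(\bx-\frac23(d\cdot\bx)d\bigr)$. By
Lemma \ref{reps} and Taylor's formula,
$(-1)^\ell T_3\varphi=\sum_{n\ge0}(-2/3)^nA_n\varphi$. Since $A_0=4$ and
$A_1\varphi=4\ell\varphi$, the left side of (\ref{eq3}) is a multiple of $\varphi$.

Normalize $\varphi$ to have Gauss norm $1$. We have $(d\cdot\nabla)^2=\nabla^2+2N_d$
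with $N_d=\sum_{i<j}d_id_j\partial_i\partial_j$. So for $n\ge2$,
$$2^nA_n\varphi=2\cdot\frac{2^n}{n!}\sum_d(d\cdot\bx)^nN_d(d\cdot\nabla)^{n-2}\varphi .$$
The summand is an integral polynomial of degree $2n$, homogeneous in $d$. A
monomial of even degree has sum $0$ or $4$ over the four vectors $d$. Also
$\val(2^n/n!)=\sigma(n)\ge1$. Hence $2^nA_n\varphi$ is divisible by $16$.
\end{proof}

\subsection{Local expansions}\label{s4,s2}
We use three systems of linear coordinates $(s,u,v)$. Each comes with a scale
$\rho$ and a polynomial $P_0$ dividing $P_\varphi$.

\smallskip
\noindent{\bf H1.} $(x,y,z)=(u,v,s)$, with $\rho=2$ and $P_0=(u^2-v^2)^a(uv)^b$.

\noindent{\bf H2.} $(x,y,z)=(s+u,s-u,v)$, with $\rho=2$ and $P_0=u^av^b$.

\noindent{\bf H3.} $(x,y,z)=(s+u+v,\ s+\omega u+\omega^2v,\ s+\omega^2u+\omega v)$, with
$\rho=4$ and $P_0=(u^3-v^3)^a$.
\smallskip

In each case let $\Phi(u,v)$ be the restriction of $\varphi$ to $s=1$.

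\begin{prop}\label{local}
In each of the three cases there is $c\in\BC_2^\times$ such that
$$c\,\Phi(\rho u,\rho v)\in P_0(u,v)+\fm[u,v].$$
\end{prop}
\begin{proof}
Put $m_{\alpha,\beta}=\partial_u^\alpha\partial_v^\beta\Phi(0,0)$, $n=\alpha+\beta$ and
$M=\max|m_{\alpha,\beta}|>0$. We write $O(t)$ for a quantity of absolute value at
most $|t|M$. In a formula for some $m_{\alpha,\beta}$, \emph{lower terms} means an
$\CO$-linear combination of derivatives $m_{\alpha',\beta'}$ of smaller total order.

By homogeneity, $\partial_s^j\partial_u^\alpha\partial_v^\beta\varphi$ takes the value
$j!\binom{\ell-n}jm_{\alpha,\beta}$ at $(s,u,v)=(1,0,0)$. In cases H1 and H3 the change
of coordinates lies in $GL_3(\CO)$. So in those cases every derivative of
$4R\varphi$ at this point is $O(4)$.

\medskip
{\bf Case H1.} The symmetries give $m_{\beta,\alpha}=(-1)^am_{\alpha,\beta}$, and
$m_{\alpha,\beta}=0$ unless $\alpha\equiv\beta\equiv b\pmod2$. Laplace's equation
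reads
\begin{equation}\label{lap1}
m_{\alpha+2,\beta}+m_{\alpha,\beta+2}=-2\binom{\ell-n}2m_{\alpha,\beta}=O(2).
\end{equation}
At the base point the vector fields $L_j$ take the values $-\partial_v$,
$\partial_u$ and $0$. So the fourth order part of $Q$ there is
$\partial_u^2\partial_v^2$. Differentiating (\ref{eq5}) gives
$$m_{\alpha+2,\beta+2}=\text{lower terms}+O(4).$$
Together with (\ref{lap1}), this shows that
$m_{\alpha,\beta}=\text{lower terms}+O(2)$ whenever
$\lfloor\alpha/2\rfloor+\lfloor\beta/2\rfloor\ge2$. By induction on $n$ we get
$M=\max(|m_{b,b}|,|m_{b+2,b}|)$. If $a=0$, then (\ref{lap1}) gives
$m_{b+2,b}=-\binom{\ell-2b}2m_{b,b}$. If $a=1$, then $m_{b,b}=0$. In both cases
$$M=|m_{b+2a,b}|.$$

The coefficient of $u^\alpha v^\beta$ in $\Phi(2u,2v)$ has absolute value
\begin{equation}\label{coef}
2^{-\sigma(\alpha)-\sigma(\beta)}|m_{\alpha,\beta}|.
\end{equation}
Let $a=0$. Among the pairs of the allowed parity, $\sigma(\alpha)+\sigma(\beta)$ has
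its only minimum at $(b,b)$. So the term $(uv)^b$ is strictly the largest.

Let $a=1$. The diagonal terms vanish, and we may take $\alpha>\beta$. Then
$\sigma(\alpha)+\sigma(\beta)\ge2b+1$, with equality only for
$(\alpha,\beta)=(b+2^j,b)$, $j\ge1$. For $j\ge2$, repeated use of (\ref{lap1}) gives
$$m_{b+2^j,b}=\pm m_{b+2^{j-1},b+2^{j-1}}+O(2)=O(2).$$
So the terms $u^{b+2}v^b$ and $u^bv^{b+2}$ are strictly the largest. Their
coefficients are opposite, as required.

\medskip
{\bf Case H2.} Here $m_{\alpha,\beta}=0$ unless $\alpha\equiv a$ and
$\beta\equiv b\pmod2$. Laplace's equation is
$(\partial_s^2+\partial_u^2+2\partial_v^2)\varphi=0$, so
\begin{equation}\label{lap2}
m_{\alpha+2,\beta}=O(2).
\end{equation}
The four pairs $(d\cdot\bx,\ d\cdot\nabla)$ are $(2t\pm v,\ \partial_t\pm\partial_v)$ with
$t\in\{s,u\}$. We apply $\partial_u^\alpha\partial_v^\beta$ to (\ref{eq3}), evaluate at
the base point, and consider the terms $A_j$ separately.

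In $A_2\varphi$ the multiples of $v^2$ cancel by Laplace's equation. What remains
is
$$\frac49A_2\varphi=\frac{16}9\Bigl(s^2(\partial_s^2+\partial_v^2)
+u^2(\partial_u^2+\partial_v^2)+2v(s\partial_s+u\partial_u)\partial_v\Bigr)\varphi .$$
This contributes $\frac{16}9(m_{\alpha,\beta+2}+\text{lower terms})$.

For $j\ge3$ expand
$$\frac{(2t\pm v)^j}{j!}=\sum_{i=0}^j\frac{(2t)^i}{i!}\,\frac{(\pm v)^{j-i}}{(j-i)!}.$$
All derivatives of the $i$-th summand at the base point lie in $\BZ_2$, and they
lie in $2\BZ_2$ if $i\ge1$. Once $(\partial_t\pm\partial_v)^j$ is expanded as well, the
sum over the two signs kills or doubles each term. So the terms of
$(-2/3)^jA_j\varphi$ contribute $O(32)$, except those with $j=3$ and $i=0$. These
have the factor $v^3/3!$ and three derivatives, so they contribute $16$ times
lower terms.

After division by $16$ we obtain
$$m_{\alpha,\beta+2}=\text{lower terms}+O(2).$$
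With (\ref{lap2}) and induction this gives $M=|m_{a,b}|$. Among the pairs of the
allowed parity, $\sigma(\alpha)+\sigma(\beta)$ has its only minimum at $(a,b)$. The
claim follows from (\ref{coef}).

\medskip
{\bf Case H3.} The symmetries give $m_{\beta,\alpha}=(-1)^am_{\alpha,\beta}$, and
$m_{\alpha,\beta}=0$ unless $\alpha\equiv\beta\pmod3$. Since
$x^2+y^2+z^2=3(s^2+2uv)$, Laplace's equation reads
$$m_{\alpha+1,\beta+1}=-\binom{\ell-n}2m_{\alpha,\beta}.$$
Put $b_j=m_{j,0}$. Then every $m_{\alpha,\beta}$ is an integer multiple of
$b_{|\alpha-\beta|}$.

Introduce the operators
$$J=u\partial_u-v\partial_v,\qquad E=s\partial_u-v\partial_s,\qquad
E'=s\partial_v-u\partial_s .$$
They satisfy $EJ=(J+1)E$ and $E'J=(J-1)E'$. The three operators $L_j$ are
$$\frac{\varpi}3\,(\zeta E-\zeta^{-1}E'-J),\qquad\zeta^3=1.$$
In the sum of their fourth powers, a word survives only if the numbers of
letters $E$ and $E'$ are congruent modulo $3$. The four words in $E,E,E,J$ have
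sum $(4J+6)E^3$, and the four words in $E',E',E',J$ have sum $(4J-6)E'^3$. The
other surviving words commute with $J$, and so does $C$. Therefore
$$Q=Q_0+\tfrac13(2J+3)E^3+\tfrac13(3-2J)E'^3,$$
where $Q_0$ commutes with $J$. By Lemma \ref{T5}, $Q_0$ is integral.

Apply $\partial_u^j$ to (\ref{eq5}) and evaluate at the base point. The term $Q_0$
involves only derivatives with $\alpha-\beta=j$, so it contributes an element of
$\CO b_j$. On $v=0$ the operator $E$ equals $s\partial_u$, so the second term
contributes $\frac13(2j+3)b_{j+3}$. The third term contributes an element of
$\CO b_{j-3}$ if $j\ge3$, and it contributes $m_{0,3}=(-1)^ab_3$ if $j=0$. Since
$(2j+3)/3$ is a unit,
\begin{align*}
b_{j+3}&\in\CO b_j+\CO b_{j-3}+O(4)\qquad(j\ge3),\\
(1+(-1)^a)\,b_3&\in\CO b_0+O(4).
\end{align*}
The first line gives $M=\max(|b_0|,|b_3|)$. The coefficient of $u^\alpha v^\beta$ in
$\Phi(4u,4v)$ has absolute value $2^{-n-\sigma(\alpha)-\sigma(\beta)}|m_{\alpha,\beta}|$.

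Let $a=0$. The second line gives $|b_3|\le\max(2|b_0|,M/2)$, so $M\le2|b_0|$. Every
nonconstant coefficient has absolute value at most $M/4<|b_0|$.

Let $a=1$. Then $b_0=0$ and $M=|b_3|$. The coefficients of $u^3$ and $v^3$ are
opposite and have absolute value $2^{-5}M$. Every other nonzero coefficient has
$n\ge5$, so its absolute value is at most $2^{-6}M$.
\end{proof}

\subsection{Rational points}\label{s4,s3}

\begin{proof}[Proof of Theorem \ref{thm2}]
In each of the three cases $P_0$ is homogeneous, has Gauss norm $1$ and divides
$\Phi$. By Proposition \ref{local} and Gauss's lemma, a nonzero multiple of
$(\Phi/P_0)(\rho u,\rho v)$ lies in $1+\fm[u,v]$. So $\varphi/P_0$ has no zero with
$s\in\CO^\times$ and $u,v\in\rho\CO$. The same then holds for its divisor
$\varphi/P_\varphi$.

The polynomial $\varphi/P_\varphi$ is homogeneous and is invariant under signed
permutations. So it suffices to move a primitive vector of $\BZ^3$ into one of
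these three regions. If it has one odd coordinate, take that to be $z$ and use
H1. If it has two, arrange that $z$ is even and $x\equiv y\pmod4$, and use H2. If
it has three, arrange that $x\equiv y\equiv z\pmod4$, and use H3.
\end{proof}

\section{Central values}\label{s5}

We end with the consequences for $L$-functions. Let $\pi$ be the automorphic
representation of a newform with trivial character. Let $K$ be an imaginary
quadratic field, $\chi$ a character of $\BA_K^\times/K^\times\BA^\times$, and $\pi_\chi$
the associated representation of $GL_2(\BA)$. We need the following part of
Waldspurger's theorem \cite{Wa}. Suppose that $K$ embeds in a quaternion algebra
to which $\pi$ transfers, and that some form $\phi$ in the transfer satisfies
$$\int_{K^\times\BA^\times\backslash\BA_K^\times}\phi(t)\chi(t)^{-1}dt\ne0 .$$
Then $L(1/2,\pi\times\pi_\chi)\ne0$. The passage from a nonzero value of $\phi$ to a
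nonzero period is as in \cite{MV,MW}.

\begin{thm}\label{thm3}
\begin{enumerate}
\item Let $\pi$ have level $6$ and weight $k$. Suppose that neither $2$ nor $3$
splits in $K$, and that $K$ is not $\BQ(\sqrt{-1})$, $\BQ(\sqrt{-3})$ or
$\BQ(\sqrt{-6})$. Then $L(1/2,\pi\times\pi_\chi)\ne0$ for some $\chi$ which is
unramified at all finite places and has $\chi_\infty(t)=(t/\bar t)^{k/2}$.
\item Let $\pi$ have level $2$, and let $\varphi$ be its Hecke harmonic. Let
$n=x^2+y^2+z^2$ be squarefree, with $x,y,z\in\BZ$ and $P_\varphi(x,y,z)\ne0$. Then
$L(1/2,\pi\times\pi_\chi)\ne0$ for some class group character $\chi$ of
$\BQ(\sqrt{-n})$. If $P_\varphi=1$, this applies to every imaginary quadratic field
in which $2$ does not split.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The ring $\CO_K$ embeds in $\CO_B$. Its fixed point $\tau$ has $e(\tau)=1$, so
$f(\tau)\ne0$ by Theorem \ref{thm1}. Let $\phi$ be the adelic lift of $f$ with base
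point $\tau$. Its restriction to the compact group
$K^\times\BA^\times\backslash\BA_K^\times$ is nonzero at $1$. It is invariant under
$\widehat\CO_K^\times$, and transforms under $\BC^\times$ by $(t/\bar t)^{\pm k/2}$. So it
has a nonzero Fourier coefficient at an unramified character of this infinity
type. Replacing $\chi$ by its conjugate fixes the sign and does not change
$\pi_\chi$.

(2) The map $\sqrt{-n}\mapsto\bx$ embeds $\CO_K$ in $\CH$. Indeed, if
$n\equiv3\pmod4$ then $x,y,z$ are odd, so $(1+\bx)/2\in\CH$. Evaluating the
polynomial-valued adelic lift of $\varphi$ at $\bx$ gives a form $\phi$ which is right
invariant under $\widehat\CO_K^\times$ and $\BC^\times$. By Theorem \ref{thm2},
$\phi(1)=\varphi(\bx)\ne0$. So $\phi$ restricts to a nonzero function on the class
group, and one of its Fourier coefficients is nonzero. The last assertion
follows from the three squares theorem.
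\end{proof}

For $K$ of discriminant $-19$, $-43$, $-67$ or $-163$ the character in (1) is
unique. For these fields the theorem therefore gives the nonvanishing of a
specified central value for every newform of level $6$.

\begin{thebibliography}{99}

\bibitem{AW} K. Ardakov and S. Wadsley, \emph{On irreducible representations of
compact $p$-adic analytic groups}, Ann. of Math. \textbf{178} (2013).

\bibitem{BC} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des
courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld},
Ast\'erisque \textbf{196--197} (1991), 45--158.

\bibitem{BH} A. Burungale and H. Hida, \emph{Andr\'e--Oort conjecture and
nonvanishing of central $L$-values over Hilbert class fields}, Forum Math. Sigma
\textbf{4} (2016).

\bibitem{Co} P. B. Cohen, \emph{Humbert surfaces and transcendence properties of
automorphic functions}, Rocky Mountain J. Math. \textbf{26} (1996).

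\bibitem{El} N. Elkies, \emph{Shimura curve computations}, Algorithmic Number
Theory (ANTS-III), Lecture Notes in Comput. Sci. \textbf{1423}, Springer, 1998.

\bibitem{Fu} W. Fu, \emph{Sharp bounds for multiplicities of Bianchi modular
forms}, Ann. of Math. \textbf{200} (2024).

\bibitem{GS} S. Gun and B. Saha, \emph{On the zeros of weakly holomorphic modular
forms}, arXiv:1405.6069.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $GL(2)$},
Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem{Jin} S. Jin, \emph{Zagier's central period conjecture and determination
of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

\bibitem{Ko} W. Kohnen, \emph{Transcendence of zeros of Eisenstein series and
other modular functions}, Comment. Math. Univ. St. Pauli \textbf{52} (2003).

\bibitem{MW} K. Martin and J. Wiebe, \emph{Zeroes of quaternionic modular forms
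and central $L$-values}, arXiv:2001.03242.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of
Rankin/Selberg $L$-functions}, Analytic Number Theory, Clay Math. Proc.
\textbf{7}, 2007.

\bibitem{OWY} H. Ochiai, S. Wakatsuki and S. Yokoyama, \emph{Computations of
algebraic modular forms associated with the definite quaternion algebra of
discriminant $2$}, arXiv:2312.15893.

\bibitem{Pan} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions},
arXiv:2012.11845.

\bibitem{SW} H. Shiga and J. Wolfart, \emph{Criteria for complex multiplication
and transcendence properties of automorphic functions}, J. Reine Angew. Math.
\textbf{463} (1995).

\bibitem{Tr} P. Tretkoff, \emph{Transcendence of zeros of automorphic forms for
cuspidal triangle groups}, arXiv:1809.09656.

\bibitem{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$
automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985),
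173--242.

\bibitem{Ya} Y. Yang, \emph{Schwarzian differential equations and Hecke eigenforms
on Shimura curves}, arXiv:1110.6284.

\end{thebibliography}

\end{document}
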